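# A converse to Springer theory: Steinberg varieties, Weyl group invariants and Slodowy varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every conical symplectic resolution has a Weyl group $W$, which acts on its cohomology and maps to the top Borel–Moore homology of its Steinberg variety. We prove that the main theorems of Springer theory characterize the classical examples. If $W$ spans this homology group, or if the only $W$-invariant cohomology classes are the constants, then the resolution is the product of a Slodowy variety and a vector space. If $W$ gives a basis, then the Slodowy variety is $T^*(G/B)$. We also characterize Slodowy varieties as the symplectic resolutions whose exceptional locus is a union of smooth divisors. Finally, we characterize Springer fibres, among the fibres of all projective symplectic resolutions, by one quadratic relation in cohomology.

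## 1. Introduction

Let $\mathfrak g$ be a complex semisimple Lie algebra with Weyl group $W$, flag variety $\mathcal B$ and nilpotent cone $\mathcal N$. The moment map $T^*\mathcal B\to\mathcal N$ is a resolution of singularities, and its fibre over $e$ is the Springer fibre $\mathcal B_e$. Two theorems lie at the centre of Springer theory [BM1, BM2, KL, CG]:

- **(1.1)** The only $W$-invariants in $H^\bullet(\mathcal B_e)$ are the constants.
- **(1.2)** The group algebra $\mathbb QW$ is isomorphic to the top Borel–Moore homology of the Steinberg variety $T^*\mathcal B\times_{\mathcal N}T^*\mathcal B$.

Douglass and Röhrle [DR] used these results and their parabolic forms to compute the homology of generalized Steinberg varieties. They worked axiomatically, with applications to other spaces in mind. Symplectic resolutions are the natural candidates, and we determine for which of them (1.1) and (1.2) hold.

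A *conical symplectic resolution* is a projective birational morphism $\pi\colon X\to Y=\operatorname{Spec}R$ of the following kind. The variety $Y$ is normal, and $X$ is smooth and connected, of dimension $2n$, with a symplectic form $\omega$. The group $\mathbb C^*$ acts compatibly on both, $R=\bigoplus_{k\ge0}R_k$ with $R_0=\mathbb C$, and $\omega$ has weight $\ell>0$.

Namikawa [N1] attached a Weyl group $W$ to $\pi$, and McGerty and Nevins [MN] extended the Springer action to this setting. With $Z=X\times_YX$, they obtain an algebra homomorphism
$$\theta\colon \mathbb QW\longrightarrow \operatorname{End}(R\pi_*\mathbb Q_X)\cong H_{4n}(Z)^{\rm op}.$$
This map is surjective exactly when there is a Springer correspondence for $\pi$. By this we mean that, over $\mathbb C$, the multiplicity spaces of the distinct simple summands of $R\pi_*\mathbb C_X$ are irreducible, pairwise non-isomorphic representations of $W$.

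For an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak g$, put $S_e=(e+\ker\operatorname{ad}f)\cap\mathcal N$. The preimage $\widetilde S_e$ of $S_e$ in $T^*\mathcal B$ is the *Slodowy variety* of $e$. We say that $X$ is *of Slodowy type* if it is isomorphic, as a symplectic variety, to $\widetilde S_e\times V$ for some $\mathfrak g$ (possibly zero), some $e$, and some symplectic vector space $V$.

**Theorem A.** *If $\theta$ is surjective, then $X$ is of Slodowy type. Moreover, $\theta$ is bijective if and only if $X\cong T^*\mathcal B\times V$ for some $\mathfrak g$ and $V$.*

**Theorem B.** *For a conical symplectic resolution, the following are equivalent.*

- *(a) $X$ is of Slodowy type.*
- *(b) $H^\bullet(X,\mathbb Q)^W=\mathbb Q$.*
- *(c) Some basis $x_1,\dots,x_r$ of $H^2(X,\mathbb R)$ satisfies $x_1^2+\dots+x_r^2=0$.*
- *(d) The fibres of every elementary contraction of $X$ have dimension at most one.*
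- *(e) The exceptional locus of $\pi$ is a union of smooth divisors.*

Conditions (c), (d) and (e) mention neither a group nor a Lie algebra. The recent proof of Kaledin's conjecture [XZG] allows us to drop the $\mathbb C^*$-action as well.

**Theorem C.** *Let $\pi\colon X\to Y$ be any projective birational morphism from a smooth symplectic variety onto a normal variety, and let $F$ be a fibre. The following are equivalent.*

- *(i) The completion of $X$ along $F$ is isomorphic to that of some $\widetilde S_e\times V$ along $\mathcal B_e\times 0$.*
- *(ii) $F_{\rm red}$ is isomorphic to a Springer fibre.*
- *(iii) Some basis $x_1,\dots,x_r$ of $H^2(F,\mathbb R)$ satisfies $\sum x_j^2=0$.*

*If the exceptional locus of $\pi$ is a union of smooth divisors, then these conditions hold for every fibre.*

In particular, a fibre of a symplectic resolution that is homotopy equivalent to a Springer fibre is itself a Springer fibre. Only Theorem C uses [XZG].

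In dimension two, the conditions of Theorem B always hold, and (a) is the theorem of Brieskorn and Slodowy that Du Val singularities are subregular slices [Bri, Sl]. Lehn, Namikawa and Sorger [LNS] extended the deformation-theoretic part of that theorem to all slices, starting from a given Lie algebra. Namikawa [N3, N4] characterized nilpotent cones and orbit closures by conditions on their equations and generators. The closest compact analogue of Theorem B is the characterization of $G/B$ by its elementary contractions, due to Occhetta, Solá Conde, Watanabe and Wiśniewski [OSWW].

Several ideas in the proof come from earlier work. On surfaces, principal bundles were built from $(-2)$-curves by Friedman and Morgan [FM], Chen and Leung [CL], and Grojnowski and Shepherd-Barron [GS]. Cartan matrices of symplectic contractions appear in Wierzba [Wi]. Our induction over roots follows Demazure [De] and Broer [Bro], and chains of rational curves play a similar role in [OSWW].

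In §2 we collect known facts. In §3 we show that each of our hypotheses forces the elementary contractions to contract $\mathbb P^1$-bundles. In §4 we construct from these a Lie algebra bundle with a nilpotent section, and we prove that it descends to $Y$. In §5 we show that the resulting map to a Slodowy variety is an isomorphism, after a vector space has been split off. The three theorems are deduced in §6.

## 2. Preliminaries

**2.1.** Until §6.3, $\pi\colon X\to Y$ is a conical symplectic resolution. We write $o$ for the vertex of $Y$, $\mathfrak m$ for its ideal, and $F=\pi^{-1}(o)$. The group $\mathbb C^*$ acts on functions, forms and sections by pull-back, and a subscript $k$ on a module denotes its part of weight $k$.

The following facts are standard [BPW, §2], [N2]. The inclusion $F\subset X$ is a homotopy equivalence, $H^k(X,\mathcal O_X)=0$ for $k>0$, and $H^2(X,\mathbb R)=N^1(X/Y)$. The cone of curves of $X$ is rational polyhedral. Each extremal ray contains a rational curve and is contracted by an *elementary contraction* $\varphi\colon X\to X'$ over $Y$. If $h$ is an ample class, then $H^2(X,\mathbb R)=\mathbb Rh\oplus\varphi^*N^1(X'/Y)$.

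**2.2.** Let $\varphi\colon X\to X'$ be $\pi$ or an elementary contraction. We use the following results of Kaledin and Namikawa [Ka, §2], [N1].

- **(2.2.1)** $X'$ is klt and has finitely many symplectic leaves. They are the components of the strata defined by iterated singular loci, so every vector field is tangent to them. The map $\varphi$ is an isomorphism over the open leaf. Over a leaf of codimension $2k$, its fibres have constant dimension at most $k$.
- **(2.2.2)** Near a point of a leaf of codimension two, $\varphi$ is analytically the product of a polydisc with the minimal resolution $\widetilde\Sigma$ of a Du Val singularity, and $\omega$ is nondegenerate on $\widetilde\Sigma$. Every exceptional prime divisor maps onto the closure of such a leaf.
- **(2.2.3)** If $g\colon M\to X$ is a morphism from a smooth variety, then $\ker d(\varphi g)\subseteq\ker g^*\omega$ at a general point of $M$.

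On a smooth divisor $E\subset X$, the kernel of $\omega|_E$ is the *characteristic foliation*. Contraction with $\omega$ identifies its cotangent bundle with $\mathcal O(E)|_E$. If its leaves are the fibres of a $\mathbb P^1$-bundle $p$, with relative canonical bundle $K_p$, this reads
$$\mathcal O(E)|_E\cong K_p. \tag{2.2.4}$$

**2.3.** The universal Poisson deformation of $X$ is a smooth, topologically trivial family $\mathcal X\to H^2(X,\mathbb C)$ whose general fibre is affine. The universal Poisson deformation of $Y$ is a family $\mathcal Y\to H^2(X,\mathbb C)/W$ [N1]. The map $\mathcal X\to\mathcal Y$ is small and generically Galois with group $W$. Intermediate extension of the deck transformations, followed by restriction to $Y$, defines $\theta$ [MN].

We record two consequences. First, $W$ acts on $H^\bullet(X)=H^\bullet(\mathcal X)$ by ring automorphisms. Indeed, this ring embeds equivariantly in the cohomology of the Galois locus, since it restricts isomorphically to a general fibre.

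Second, for every nonconstant $f\colon\mathbb P^1\to X$ we have
$$\dim_{[f]}\operatorname{Hom}(\mathbb P^1,X)\ge 2n+1. \tag{2.3.1}$$
To see this, restrict $\mathcal X$ to a general line through $0$. The total space has dimension $2n+1$ and trivial canonical bundle, and all its complete curves lie in $X$.

**2.4.** We need two general theorems. Let $f\colon M\to N$ be a projective resolution of a quasi-projective variety such that $(N,\Delta)$ is klt for some $\Delta\geq0$.

- **(2.4.1)** The map $\pi_1(M)\to\pi_1(N)$ is an isomorphism [Ta].
- **(2.4.2)** If a vector bundle on $M$ and its dual are both $f$-nef, then it is the pull-back of a vector bundle on $N$ [GKPT, Theorem 1.2].

## 3. Elementary contractions

**3.1.** Call a leaf *deep* if its codimension is at least four. An elementary contraction $\varphi\colon X\to X'$ is *thin* if its fibres over every deep leaf of codimension $2k$ have dimension less than $k$. We call $X$ thin if all its elementary contractions are thin.

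**Proposition 3.1.1.** *The exceptional locus of a thin elementary contraction is a smooth connected divisor $E$. There is an equivariant $\mathbb P^1$-bundle $p\colon E\to\mathcal H$ whose fibres span the contracted ray. Moreover, $H^k(\mathcal H,\mathcal O)=0$ for $k>0$, and $\mathcal O(\mathcal H)$ is nonnegatively graded, with only the constants in weight zero.*

The proof occupies §3.2 and §3.3. Both use the following consequence of thinness: the parts of $X$ and of $X\times_{X'}X$ lying over deep leaves have dimensions at most $2n-3$ and $2n-2$, respectively.

**3.2.** Choose a rational curve of least degree in the ray. Let $\mathcal H$ be a component of the normalized space of rational curves that contains it [Ko, II.2]. Denote the universal $\mathbb P^1$-bundle by $p\colon\mathcal U\to\mathcal H$, and the evaluation map by $u\colon\mathcal U\to X$. The curves in this family cannot break, so $\mathcal H$ is projective over $X'$. By (2.3.1), $\dim\mathcal H\ge2n-2$.

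Call a member $f\colon\mathbb P^1\to X$ *standard* if
$$f^*T_X\cong\mathcal O(2)\oplus\mathcal O^{2n-2}\oplus\mathcal O(-2).$$
Members over leaves of codimension two are standard, by (2.2.2). By bend and break, only finitely many members pass through two distinct points. Hence the members over deep leaves form a family of dimension at most $2n-4$. The nonstandard locus therefore has codimension at least two in $\mathcal H$.

On the other hand, this locus is locally defined by one equation. Trivialize $p$ locally, and consider the complex
$$T_p(-1)\longrightarrow u^*T_X(-1)\longrightarrow K_p(-1)$$
in degrees $-1,0,1$, given by $du$ and its transpose under $\omega$. On each fibre, the first map is injective on $H^0$ and the second is surjective on $H^1$. So the hypercohomology of a fibre lies in degrees $0$ and $1$, and both groups have dimension $h^0(f^*T_X(-1))-2$. The direct image of the complex is thus locally given by a square matrix. Since $f^*T_X$ is self-dual and contains $\mathcal O(2)$, the determinant of this matrix is nonzero exactly at the standard members.

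It follows that every member is standard. Then $h^0(f^*T_X)=2n+1$, so (2.3.1) shows that the space of maps is smooth at $f$. Thus $\mathcal H$ is smooth of dimension $2n-2$, and $u$ is a finite immersion. Its image $E$ is a prime exceptional divisor. Such a divisor is negative on the ray, so $E$ is the whole exceptional locus.

The kernel of $u^*\omega$ is $T_p$, so $u^*\omega$ descends to a symplectic form on $\mathcal H$. By (2.2.2), $\mathcal H\to Y$ is generically finite onto its image. Grauert–Riemenschneider vanishing gives $H^k(\mathcal H,\mathcal O)=0$ for $k>0$. The ring $A=\mathcal O(\mathcal H)$ is a graded domain that is finite over $R$, so it is nonnegatively graded with $A_0=\mathbb C$. Finally, $\operatorname{Spec}A$ is klt, because $\mathcal H$ is a crepant resolution of it.

**3.3.** It remains to show that $u$ is injective. Let $D$ be the complement of the diagonal in $\mathcal U\times_X\mathcal U$, with its reduced structure, and suppose that $D\neq\emptyset$. As $u$ is an immersion, $D$ is closed. Its components have dimension at least $2n-2$ and are finite over $X$. So each of them meets the preimage of the open leaf of $\varphi(E)$.

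Over this leaf, a fibre of $\varphi$ is a Du Val configuration of members of $\mathcal H$. A member $C$ with $v$ neighbours has $E\cdot C=v-2$, and this number is negative. Since $D\ne\emptyset$, the configuration has type $A_2$. Hence $D$ is irreducible, and its first projection to $\mathcal H$ is proper and birational.

The involution $\iota$ that exchanges the two factors acts freely on $D$ and commutes with $\mathbb C^*$. Let $\widehat D$ be an $\iota$-equivariant projective resolution of $D$. Then $\mathcal O(\widehat D)=A$, and $\widehat D/\iota$ is a resolution of $\operatorname{Spec}A^\iota$. The latter is a cone, and it is klt for a suitable boundary, being a finite quotient of a klt variety. By (2.4.1), $\widehat D/\iota$ is simply connected. But $\widehat D$ is a connected étale double cover of it. This contradiction proves Proposition 3.1.1. ∎

**3.4.** We now relate thinness to the hypotheses of the main theorems. Let $x_1,\dots,x_r$ be a basis of $H^2(X,\mathbb R)$, and put $q=\sum x_j^2$. On the fibres of an elementary contraction, $x_j$ restricts to $a_jh$, and the $a_j$ are not all zero. Hence on these fibres
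$$q=ah^2\quad\text{with }a>0. \tag{3.4.1}$$
If the basis is orthonormal for a $W$-invariant inner product, then $q$ is $W$-invariant. So **(b) implies (c)**. By (3.4.1), **(c) implies (d)**. Clearly **(d) implies that $X$ is thin**.

**Proposition 3.4.2.** *If $\theta$ is surjective, or if (e) holds, then $X$ is thin.*

*Proof.* Suppose that $\varphi$ is not thin. Then there is an irreducible $P\subset X$ of codimension $c\ge2$ such that $\varphi|_P$ has general fibres of dimension $c$. Let $P_s$ be a component of a general fibre. Applying (2.2.1) to $\pi$ gives $\dim\pi(P)=2n-2c$.

Assume first that $\theta$ is surjective. By the decomposition theorem, the perverse sheaf $R\pi_*\mathbb Q_X[2n]$ is a direct sum $K'\oplus K''$. Here $K'$ collects the simple summands whose supports have codimension at most two. The supports of the other summands have codimension at least four, so $K''$ does not contribute to $H^0(X)$ or $H^2(X)$. Thus the projection $\epsilon$ onto $K'$ fixes $1$ and $h$.

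By assumption, $\epsilon\in\theta(\mathbb QW)$. So $\epsilon$ commutes with multiplication by the invariant class $q$. Write $c=2j+k$ with $k\in\{0,1\}$. Then $\epsilon$ fixes $q^jh^k\in H^{2c}(X,\mathbb R)$. By the support condition for intersection complexes, $\mathcal H^{2c-2n}(K')$ has support of dimension less than $2n-2c$. Hence $q^jh^k$ vanishes on the fibre of $\pi$ over a general point of $\pi(P)$. But (3.4.1) shows that its integral over $P_s$ is positive, a contradiction.

Now assume (e), and choose a smooth exceptional prime divisor $E\supset P$. By (2.2.2) and (2.2.3), the general characteristic leaf of $E$ is a complete rational curve. Every point of $E$ lies on a limit of such curves, and the support of a limit is a union of leaves. So all leaves are smooth complete rational curves. By Reeb stability, they are the fibres of a holomorphic $\mathbb P^1$-bundle $p$.

At a general point of $P$, (2.2.3) and a count of dimensions give $TP_s=(TP)^\perp\supseteq(TE)^\perp$. So $P_s$ is a union of fibres of $p$. By (2.2.4), $-E$ is positive on these fibres, and so it is $\varphi$-ample. Choose a curve in $P_s$ that is not a fibre of $p$, and pull $p$ back to its normalization. This gives a ruled surface mapping finitely to $P_s$, on which $-K_p$ is ample. That is impossible, since $K_p^2=0$ on a ruled surface. ∎

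## 4. A Lie algebra bundle

**4.1.** In this section and the next, $X$ is thin. Let $p_i\colon E_i\to\mathcal H_i$, for $i\in I$, be the bundles attached to the extremal rays, and let $C_i$ be a fibre of $p_i$. The $E_i$ are distinct, since $C_i$ is a characteristic leaf of $E_i$. Put $a_{ij}=-E_j\cdot C_i$.

We claim that $(a_{ij})$ is a Cartan matrix of finite type. By (2.2.4), $a_{ii}=2$. If $\pi(E_i)\ne\pi(E_j)$, then $a_{ij}=0$. The divisors with a common image meet one transversal surface $\widetilde\Sigma$ as in (2.2.2). There $E_i$ cuts out $d_i\geq1$ fibres of $p_i$, and
$$-d_ia_{ij}=(E_i\cdot E_j)_{\widetilde\Sigma}.$$
This intersection matrix is symmetric and negative definite, with nonnegative entries off the diagonal. The claim follows.

Let $G\supset B\supset T$ be the adjoint group with $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$, together with a Borel subgroup and a maximal torus. Let $\mathfrak g\supset\mathfrak b$ be the Lie algebras of $G$ and $B$. The nilradical $\mathfrak n$ of $\mathfrak b$ is the sum of the positive root spaces. For $\lambda=\sum m_i\alpha_i$, put $\mathcal L_\lambda=\mathcal O(\sum m_iE_i)$. This bundle has degree $-\langle\lambda,\alpha_i^\vee\rangle$ on $C_i$. It is therefore nef when $\lambda$ is antidominant, and ample when $\lambda$ is also regular.

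Linearize $\mathcal L_{\alpha_i}$ so that its canonical section $\sigma_i$ has weight $\ell$, and extend multiplicatively. Since $\omega$ has weight $\ell$, the isomorphism $\mathcal L_{\alpha_i}|_{E_i}\cong K_{p_i}$ is then equivariant.

Our goal in this section is the following.

**Theorem 4.1.1.** *There are an equivariant bundle $\mathcal G$ of Lie algebras on $Y$ with fibre $\mathfrak g$, a section $\phi$ of $\mathcal G$ of weight $\ell$, and an equivariant bundle of Borel subalgebras $\mathfrak b_x\subset\mathcal G_{\pi(x)}$ on $X$, with the following properties.*

1. *The line bundles attached to $(\mathfrak b_x)$ are the $\mathcal L_\lambda$.*
2. *For each $y\in Y$, the element $\phi(y)$ is nilpotent, and $x\mapsto\mathfrak b_x$ is a finite map from $\pi^{-1}(y)$ onto the Springer fibre of $\phi(y)$.*

**4.2.** Write $H^k(\lambda)=H^k(X,\mathcal L_\lambda)$. The $E_i$ are exceptional, so $H^0(\sum m_i\alpha_i)=R\prod\sigma_i^{m_i}$ whenever all $m_i\geq0$. Proposition 3.1.1 and the restriction sequence to $E_i$ give
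$$H^1(\alpha_i)\cong H^1(E_i,K_{p_i})\cong\mathcal O(\mathcal H_i),\qquad H^k(\alpha_i)=0\quad(k\ge2).$$
So all weights in $H^\bullet(\alpha_i)$ are nonnegative. Let $\xi_i\in H^1(\alpha_i)_0$ be the class corresponding to $1$. It spans $H^1(\alpha_i)_0$ and has trace $1$ on every fibre of $p_i$.

**Lemma 4.2.1.** *Let $\beta$ be a positive root that is not simple.*

1. *All weights in $H^\bullet(\beta)$ are at least $\ell$.*
2. *If $\beta=\alpha_i+\alpha_j$, then $H^1(\beta)_\ell$ is a line, and both $\sigma_i\xi_j$ and $\sigma_j\xi_i$ are nonzero.*
3. *If $\beta$ has height at least three, then $H^1(\beta)_\ell=0$.*

*Proof.* Choose $i$ with $m=\langle\beta,\alpha_i^\vee\rangle>0$. Then $\beta-\alpha_i$ is a positive root, and there is an exact sequence
$$H^k(\beta-\alpha_i)\xrightarrow{\ \sigma_i\ }H^k(\beta)\longrightarrow H^k(E_i,\mathcal L_\beta),$$
in which $\sigma_i$ raises weights by $\ell$.

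If $m=1$, then $H^\bullet(E_i,\mathcal L_\beta)=0$, and $\sigma_i$ is an isomorphism. If $m\ge2$, put $\gamma=s_i\beta+\alpha_i$. This is a nonsimple positive root of smaller height than $\beta$. Demazure's canonical isomorphism for a $\mathbb P^1$-bundle [De] gives, equivariantly,
$$H^k(E_i,\mathcal L_\beta)\cong H^{k-1}(E_i,\mathcal L_\beta\otimes K_{p_i}^{1-m})=H^{k-1}(E_i,\mathcal L_\gamma).$$
The last group lies in the exact sequence
$$H^{k-1}(\gamma)\longrightarrow H^{k-1}(E_i,\mathcal L_\gamma)\longrightarrow H^k(s_i\beta)\xrightarrow{\ \sigma_i\ }H^k(\gamma),$$
whose connecting map lowers weights by $\ell$. Statement (1) now follows by induction on the height.

For (2), one of $a_{ij},a_{ji}$ equals $-1$. The case $m=1$ then shows that $H^1(\beta)_\ell$ is a line. Now restrict to $\widetilde\Sigma$, and use $\omega$ to trivialize its canonical bundle. For each effective exceptional divisor $D$ on $\widetilde\Sigma$, adjunction gives a trace map
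$$H^1(\widetilde\Sigma,\mathcal O(D))\to H^1(D,K_D)\to\mathbb C.$$
These maps are compatible with enlarging $D$. Hence $\sigma_i\xi_j$ has the same trace as $\xi_j$, namely $d_j\neq0$. The same argument applies to $\sigma_j\xi_i$.

For (3), statement (1) gives $H^1(\beta-\alpha_i)_0=0$. This settles the case $m=1$. For $m\ge2$, it shows that $H^1(\beta)_\ell$ embeds in $H^0(E_i,\mathcal L_\gamma)_\ell$. Since $H^0(\gamma)_\ell=0$, this space embeds in the kernel of $\sigma_i$ on $H^1(s_i\beta)_0$. That kernel is zero: by (1) if $s_i\beta$ is not simple, and by (2) if it is. ∎

**4.3.** Let $N_k\subset B$ be the subgroup generated by the root groups of height at least $k$, and let $e_i$ be the simple root vectors. The $\mathcal L_\lambda$ define an equivariant $T$-bundle on $X$. The class $\sum\xi_ie_i$ lifts it to an equivariant $B/N_2$-bundle.

For $k\ge2$, the obstruction to lifting equivariantly from $B/N_k$ to $B/N_{k+1}$ lies in $\bigoplus_{\operatorname{ht}\beta=k}H^2(\beta)_0$. This group vanishes by Lemma 4.2.1(1). We thus obtain an equivariant $B$-bundle $\mathcal P$. Let $\mathfrak n_{\mathcal P}\subset\mathfrak b_{\mathcal P}\subset\mathfrak g_{\mathcal P}$ be the associated bundles.

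Consider a section $\sum c_i\sigma_ie_i$ of $\mathfrak n_{\mathcal P}/[\mathfrak n_{\mathcal P},\mathfrak n_{\mathcal P}]$, with $c_i\in\mathbb C$. It has weight $\ell$. Up to sign, the obstruction to lifting it through the roots of height two is
$$\sum_{i<j}(c_j\sigma_j\xi_i-c_i\sigma_i\xi_j)\,[e_i,e_j].$$
By Lemma 4.2.1(2), each edge of the Dynkin diagram imposes one condition, which prescribes a nonzero ratio $c_i/c_j$. The diagram is a forest, so there is a solution with all $c_i\neq0$. By Lemma 4.2.1(3), there are no further obstructions. We obtain
$$\phi\in H^0(X,\mathfrak n_{\mathcal P})_\ell,$$
whose $\alpha_i$-coordinate vanishes exactly on $E_i$.

**4.4.** Let $P_i\supset B$ be the minimal parabolic subgroup of type $i$, and let $C$ be a fibre of $p_i$. Through $P_i\to PGL_2$, the bundle $\mathcal P|_C$ induces the projectivization of an extension of $\mathcal O(1)$ by $\mathcal O(-1)$. Its class is $\xi_i|_C\ne0$, so this $PGL_2$-bundle is trivial.

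It follows that every simple $P_i$-module induces a projectively trivial bundle on $C$. This bundle has degree zero, because the weights of the module are stable under $s_i$. So it is trivial. Since $H^1(C,\mathcal O)=0$, all $P_i$-modules induce trivial bundles on $C$.

Consequently, $\mathfrak g_{\mathcal P}|_{E_i}$ and $\phi|_{E_i}$ are pulled back from $\mathcal H_i$. Along $C$, the parabolic subalgebra of type $i$ is constant, and $x\mapsto\mathfrak b_x$ has degree one. So this map identifies $C$ with a line of type $i$ in the flag variety.

Let $\mathcal Q\to X$ be the bundle of Borel subalgebras of $\mathfrak g_{\mathcal P}$. Let $\mathcal Q^\phi\subset\mathcal Q$ consist of the Borel subalgebras that contain the value of $\phi$. For a sequence $\mathbf i=(i_1,\dots,i_m)$, with $m\geq0$, define
$$Z_{\mathbf i}=\{(x_0,\dots,x_m)\in X^{m+1}\mid (x_{k-1},x_k)\in E_{i_k}\times_{\mathcal H_{i_k}}E_{i_k}\text{ for all }k\}.$$
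This scheme is proper over $Y$. Transport along the successive curves identifies $x_m^*\mathfrak g_{\mathcal P}$ with $x_0^*\mathfrak g_{\mathcal P}$ and preserves $\phi$. Hence there is a morphism
$$\tau_{\mathbf i}\colon Z_{\mathbf i}\to\mathcal Q^\phi,\qquad (x_0,\dots,x_m)\mapsto(x_0,\mathfrak b_{x_m}).$$

**Lemma 4.4.1.** *The images of the maps $\tau_{\mathbf i}$ with $m\le\dim\mathcal B$ cover $\mathcal Q^\phi$.*

*Proof.* Let $\mathfrak b'$ be a Borel subalgebra containing $\phi(x)$. Choose a reduced word for the relative position of $\mathfrak b_x$ and $\mathfrak b'$. There is a unique gallery of this type joining them, so it is fixed by $\exp(t\operatorname{ad}\phi(x))$. A unipotent group that fixes two points of a line fixes the line. So $\mathfrak b_x$ and $\mathfrak b'$ are joined by a chain of at most $\dim\mathcal B$ lines in the Springer fibre of $\phi(x)$.

The line of type $i$ through $\mathfrak b_x$ lies in this Springer fibre exactly when the $\alpha_i$-coordinate of $\phi(x)$ vanishes, that is, when $x\in E_i$. In that case, the fibre of $p_i$ through $x$ maps onto the line. The chain therefore lifts, one line at a time, to a point of some $Z_{\mathbf i}$. ∎

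**4.5.** We now prove Theorem 4.1.1. For $\lambda$ antidominant, let $\mathcal M_\lambda$ be the corresponding line bundle on $\mathcal Q$. It is nef on the fibres of $\mathcal Q\to X$, and $\tau_{\mathbf i}^*\mathcal M_\lambda=x_m^*\mathcal L_\lambda$. By Lemma 4.4.1, it is nonnegative on all complete curves in $\mathcal Q^\phi$.

The group $\mathbb G_a$ acts on $\mathcal Q$, over $X$, by $\exp(t\operatorname{ad}\phi)$. Its fixed locus is $\mathcal Q^\phi$. Apply the Borel fixed point theorem to a Chow variety, as in [Hi]. This shows that every complete curve in $\mathcal Q$ is numerically equivalent to an effective invariant cycle. Each component of such a cycle lies in $\mathcal Q^\phi$ or in a fibre of $\mathcal Q\to X$. Thus $\mathcal M_\lambda$ is nef over $Y$.

Let $\Gamma\to X$ be a map from a smooth complete curve. A reduction of the induced $G$-bundle on $\Gamma$ to a parabolic subgroup can be refined to a map $\Gamma\to\mathcal Q$. The nefness of the $\mathcal M_\lambda$ therefore shows that this $G$-bundle is semistable. Its adjoint bundle is then semistable [RR], and it has degree zero, so it is nef.

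Hence the self-dual bundle $\mathfrak g_{\mathcal P}$ is $\pi$-nef. By (2.4.2), $\mathfrak g_{\mathcal P}=\pi^*\mathcal G$, where $\mathcal G=\pi_*\mathfrak g_{\mathcal P}$ is locally free. The bracket, the $\mathbb C^*$-action and $\phi$ all descend to $\mathcal G$. The map $x\mapsto\mathfrak b_x$ on $\pi^{-1}(y)$ is finite, because some $\mathcal L_\lambda$ is ample. It is onto the Springer fibre by Lemma 4.4.1. ∎

## 5. Slodowy varieties

**5.1.** In this section we prove the following theorem.

**Theorem 5.1.1.** *If $X$ is thin, then there is a symplectic isomorphism $X\cong\widetilde S_e\times V$ carrying $F$ to $\mathcal B_e\times0$, and the restriction map $H^2(\mathcal B,\mathbb Q)\to H^2(\mathcal B_e,\mathbb Q)$ is bijective.*

We first split off $V$. If $\{o\}$ is not a leaf, then there are homogeneous $f,g\in\mathfrak m$ with $\{f,g\}=1$. Their weights are less than $\ell$, so their Hamiltonian derivations are locally nilpotent. These derivations commute, and their flows lift to $X$ because $\pi$ is proper. They give an equivariant symplectic isomorphism
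$$X\cong\{f=g=0\}\times\mathbb C^2.$$
The first factor is again a thin conical symplectic resolution. By induction, we may assume that **$\{o\}$ is a leaf**.

**5.2.** Identify $\mathcal G_o$ with $\mathfrak g$, using a point of $\mathcal P$ over $F$. Then $\mathbb C^*$ acts on $\mathcal G_o$ through a cocharacter $\gamma$ of $G$. Let $\mathbb C^*$ act on $\mathfrak g$ by $t\cdot z=t^\ell\operatorname{Ad}\gamma(t)z$. The element $e=\phi(o)$ is fixed by this action. By the graded Jacobson–Morozov theorem, we may choose the slice $S=e+\ker\operatorname{ad}f$ to be stable.

Let $\mathcal I$ be the scheme of pairs $(y,g)$, where $g\colon\mathcal G_y\to\mathfrak g$ is an isomorphism of Lie algebras with $g\phi(y)\in S$. It is affine. It is smooth over $Y$, because $G\times S\to\mathfrak g$ is smooth. It carries a $\mathbb C^*$-action that fixes $(o,\mathrm{id})$.

Choose homogeneous relative coordinates at this fixed point and set them equal to zero. This gives an equivariant homomorphism $\mathcal O(\mathcal I)\to\widehat R$, where $\widehat R$ is the completion at $o$. Homogeneous elements of $\widehat R$ lie in $R$, so we have an equivariant section of $\mathcal I\to Y$. The section trivializes $\mathcal G$, and Theorem 4.1.1 yields equivariant maps
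$$\psi\colon Y\to S_e,\qquad\widetilde\psi\colon X\to\widetilde S_e,$$
such that $X\to Y\times_{S_e}\widetilde S_e$ is finite and surjective.

Put $d=\dim\mathcal B_e$ and $m=n-d$. The variety $\widetilde S_e$ is smooth and connected, of dimension $2d$. Its symplectic form $\omega_e$ has weight $\ell$.

**5.3.** We show that $\widetilde\psi$ is smooth, with symplectic fibres.

Put $Y_e=\psi^{-1}(e)$. The fibres of $\pi$ over $Y_e$ have dimension $d$, so $\dim Y_e\le2m$ by (2.2.1). For $b\in\mathcal B_e$, the fibre $X_b=\widetilde\psi^{-1}(b)$ maps finitely onto $Y_e$. Hence $X_b$ has pure dimension $2m$, and $\widetilde\psi$ is flat along it.

Choose a component $D$ of $\widetilde\psi^{-1}(\mathcal B_e)$ of dimension $2m+d=2n-d$. It maps finitely onto a component of $Y_e\times\mathcal B_e$. At a general point, $\omega|_D$ has rank at least $2n-2d=2m$. By (2.2.3), the $d$ directions along $\mathcal B_e$ lie in its kernel. So for some $b$, the form $\omega^m$ is nonzero on a component $X_b'$ of $(X_b)_{\rm red}$.

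Now compare weights in the equation
$$\omega^m\wedge\widetilde\psi^*\omega_e^d=c\,\omega^n.$$
The function $c$ has weight zero, so it is a constant. Suppose that $c=0$. Then $\omega^m$ vanishes on the fibres of $\widetilde\psi$ over regular values.

Choose a disc centred at $b$, with coordinate $t$, whose other points are regular values. By flatness, $X_b'$ lies in a component of the preimage of the disc that dominates the disc. On the normalization of this component, at a general point above $X_b'$, we have $t=z^k$ for a local coordinate $z$. The equation $\omega^m\wedge dt=0$ gives $\omega^m\wedge dz=0$. So $\omega^m$ vanishes on $\{z=0\}$, and hence on $X_b'$. This is a contradiction.

Thus $c\neq0$, which proves the assertion.

**5.4.** Next we show that $m=0$. Let $\mathcal K=\ker d\widetilde\psi$. This is a self-dual vector bundle of rank $2m$. We claim that it is $\pi$-nef. The $\mathbb C^*$-action degenerates every complete curve in $\mathbb P(\mathcal K)$ to a cycle over $F$. So it suffices to consider a map $\Gamma\to F$ from a smooth complete curve.

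The variety $M=X\times_{\widetilde S_e}\Gamma$ is smooth over $\Gamma$ and finite over $Y_e\times\Gamma$. The kernel of $\omega$ on $M$ is a line field transverse to the fibres of $M\to\Gamma$. By (2.2.3), functions from $Y$ are constant on its leaves. Since $M\to Y$ is proper, this line field defines a complete flat connection on $M\to\Gamma$.

The monodromy of this connection acts on a fibre $X_b$ by automorphisms that commute with the finite map $X_b\to Y$. So the monodromy group is finite. The tautological section $\Gamma\to M$ lies in the one-dimensional fibre over $o$, and so it is a leaf. Its normal bundle is $\mathcal K|_\Gamma$. Thus $\mathcal K|_\Gamma$ is flat with finite monodromy, and therefore nef. This proves the claim.

By (2.4.2), $\mathcal K$ is pulled back from the affine variety $Y$, so it is generated by global sections. A global section is a vector field on $X$ that is tangent to $X_b$. It induces a derivation of $R$, and this derivation preserves $\mathfrak m$ because $\{o\}$ is a leaf. So the vector field preserves the nonempty finite subscheme $X_b\cap F$ of $X_b$. It must then vanish at the points of this subscheme. Hence $\mathcal K=0$.

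**5.5.** We now know that $\widetilde\psi$ is étale and that $Y_e$ is finite. Being $\mathbb C^*$-stable, $Y_e=\{o\}$. Since $\psi$ is dominant, $\mathcal O(S_e)$ is a graded subring of $R$. So $S_e$ is a cone with vertex $e$, and $\psi$ is finite. Therefore $\widetilde\psi$ is a connected finite étale cover. By (2.4.1), $\widetilde S_e$ is simply connected, and so $\widetilde\psi$ is an isomorphism.

The classes of the $\mathcal L_{\alpha_i}$ form a basis of $H^2(X,\mathbb Q)$, because the $C_i$ span the dual space and $(a_{ij})$ is invertible. This gives the assertion about $H^2$.

It remains to match the symplectic forms. We use Moser's method, as in [N5]. The closed $2$-forms of weight $\ell$ on $X$ form a finite-dimensional space. The nondegenerate ones are the complement of the hypersurface $\{\eta\mid\eta^n/\omega^n=0\}$. So we may join $\omega$ to $\widetilde\psi^*\omega_e$ by a path $\omega_t$ of symplectic forms of weight $\ell$.

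Let $\mathsf E$ be the Euler vector field, and define $v_t$ by $\iota_{v_t}\omega_t=-\ell^{-1}\iota_{\mathsf E}\dot\omega_t$. Each $v_t$ has weight zero, so it preserves the finite-dimensional spaces $R_k$. The flow of $v_t$ therefore exists on $Y$ and consists of graded automorphisms. It lifts to $X$ by properness, and it carries one form to the other. This proves Theorem 5.1.1. ∎

## 6. Proofs of the main theorems

**6.1. Theorem B.** The exceptional locus of $T^*\mathcal B\to\mathcal N$ is the union of the smooth divisors $G\times^B\operatorname{Lie}R_u(P_i)$. The action map $G\times\widetilde S_e\to T^*\mathcal B$ is smooth. Hence (a) implies (e).

By §3.4, each of (b), (c), (d) and (e) implies that $X$ is thin. By Theorem 5.1.1, thinness implies (a), with $H^2(\mathcal B)\cong H^2(\mathcal B_e)$. Under this last condition, the restriction of the Grothendieck simultaneous resolution to the slice gives the universal Poisson deformations of $\widetilde S_e$ and $S_e$ [LNS, Theorem 1.2 and its proof].

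So Namikawa's group $W$ is the Weyl group of $\mathfrak g$, and $\theta$ is the restriction of the usual Springer action. Then (b) follows from (1.1). Together with the implications (b)⇒(c)⇒(d) of §3.4, this proves the theorem. ∎

**6.2. Theorem A.** If $\theta$ is surjective, then $X$ is thin by Proposition 3.4.2. Theorem 5.1.1 gives $X\cong\widetilde S_e\times V$, and $\theta$ is identified as in §6.1.

If $\theta$ is also injective, then the idempotent of the sign character acts nontrivially on $R\pi_*\mathbb Q_X$. It therefore acts nontrivially on a stalk $H^\bullet(\mathcal B_z)$, with $z\in S_e$. The sign character occurs in $H^\bullet(\mathcal B_z)$ only for $z=0$; see [BM2], or [DR, (1.2)] with $P=G$. So $0\in S_e$, which forces $e=0$ and $\widetilde S_e=T^*\mathcal B$. The converse is (1.2). ∎

**6.3. Theorem C.** Let $F=\pi^{-1}(y)$. By [XZG, §6], every symplectic singularity is formally isomorphic to a conical one. So $\widehat{\mathcal O}_{Y,y}\cong\widehat R$ for a conical symplectic variety $Y'=\operatorname{Spec}R$. We first show that $\widehat X=X\times_Y\operatorname{Spec}\widehat R$ is the base change of a conical symplectic resolution of $Y'$.

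Vector fields on $Y$ lift to $X$. Indeed, they lift over leaves of codimension two by (2.2.2), and the preimage of the deep leaves has codimension at least two. Hence the Euler derivation $\delta$ of $\widehat R$ lifts to $\widehat X$.

Choose an ample line bundle $L$ on $\widehat X$ whose section ring $\bigoplus_kM_k$ is generated by $M_1$ over $\widehat R$. Since $H^1(\widehat X,\mathcal O)=0$, the derivation $\delta$ lifts to $L$, and so to the section ring. Replace this lift by its semisimple part, computed on the finite-dimensional quotients $M_k/\mathfrak m^jM_k$.

Then $M_1$ is generated by finitely many eigenvectors. Their eigenvalues differ by integers, because $M_1$ is torsion-free of rank one. After adding a scalar to the lift, we may assume that they are integers. The $R$-algebra generated by these eigenvectors is bigraded, and its base change to $\widehat R$ is the section ring. Its $\operatorname{Proj}$ is an equivariant projective model $X'\to Y'$ with base change $\widehat X$. This model is smooth and crepant along its central fibre, and hence everywhere. So it is a conical symplectic resolution.

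If (iii) holds, then $X'$ satisfies (c), and Theorem 5.1.1 gives (i). Clearly (i) implies (ii). Theorem B, applied to $\widetilde S_e$, shows that (ii) implies (iii).

Finally, suppose that the exceptional locus of $\pi$ is a union of smooth divisors. Then the components of the exceptional locus of $\widehat X$ are regular divisors. Each component of the exceptional locus of $X'$ stays irreducible after base change to $\widehat R$, since the ring of functions on its normalization is a graded domain, finite over $R$. So each such component is a divisor that is smooth along the central fibre, and hence everywhere. Thus $X'$ satisfies (e), and (i) follows. ∎
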